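\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dee}{\,\mathrm{d}}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Irreducibility of random polynomials]{Irreducibility of random polynomials:\\ divisors of small Mahler measure}
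\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bary-Soroker, Koukoulopoulos and Kozma proved that a random monic polynomial of degree $n$, with coefficients in a set of $N$ consecutive integers and non-zero constant term, is irreducible with high probability if $N\ge35$, and with positive probability if $2\le N\le 34$. We give a short proof that it is irreducible with probability $1-O(N^{-1/2}n^{-1/4})$ for every $N\ge2$, wherever the $N$ integers lie. The same proof gives irreducibility with high probability for every finitely supported law of the coefficients other than a point mass.

The argument is a union bound over divisors of small Mahler measure, and it uses no prime numbers. Its main input is an elementary estimate showing that only $e^{o(d)}$ monic integer polynomials of degree $d$ have Mahler measure $o(\sqrt d)$.
\end{abstract}

\maketitle

\part{The results and the strategy}

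\section{Introduction}\label{sec:intro}

How much arithmetic does it take to show that a random polynomial of large degree is irreducible? Odlyzko and Poonen \cite{OP} conjectured in 1993 that almost all polynomials with coefficients in $\{0,1\}$ and constant term $1$ are irreducible, and Konyagin \cite{Kon} showed that almost all such polynomials of degree $n$ have no factor of degree $\le cn/\log n$. Bary-Soroker and Kozma \cite{BK} proved irreducibility for coefficients uniform in $\{1,\dots,210\}$ by comparing the factorizations modulo four primes. Breuillard and Varj\'u \cite{BV} treated general coefficients, assuming the Riemann Hypothesis for Dedekind zeta functions.

For $\CN\subset\Z$, write $\Upsilon_\CN(n)$ for the set of polynomials
\begin{equation}\label{eq:A}
A(T)=T^n+a_{n-1}T^{n-1}+\cdots+a_0
\end{equation}
with $a_0,\dots,a_{n-1}\in\CN$ and $a_0\ne0$. The main theorem of Bary-Soroker, Koukoulopoulos and Kozma \cite[Theorem 1]{BKK} concerns a set $\CN\subset[-H,H]$ of $N$ consecutive integers and degrees $n\ge\max\{n_0,(\log H)^3\}$. It says that a uniformly random element of $\Upsilon_\CN(n)$ is irreducible with probability $\ge1-n^{-c}$ when $N\ge35$, and with probability $\ge\delta$ when $2\le N\le34$, where $c,\delta,n_0$ are positive absolute constants. The proof combines joint equidistribution modulo four primes, a sieve in $\mathbb F_p[T]$, the anatomy of polynomials over finite fields, Dobrowolski's theorem and a computer calculation. Bazin \cite{Baz} refined this method and reached the optimal error term $O(n^{-1/2})$ for $N\ge10^8$.

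Recently, Kogler \cite{Kog} presented a short proof of the Odlyzko--Poonen conjecture, which he attributes to the model GPT-6 Astra. It reverses one factor of a reducible polynomial, compares autocorrelations modulo $4$, and excludes reciprocal factors with Dobrowolski's theorem. Its key estimate is specific to the set $\{0,1\}$, and other sets are left there for future work.

We prove the following stronger form of the theorem of \cite{BKK} without any of these tools.

\begin{thm}\label{thm:main}
Let $n,N\ge2$, and let $\CN$ be any set of $N$ consecutive integers. A uniformly random element of $\Upsilon_\CN(n)$ is reducible with probability $\ll N^{-1/2}n^{-1/4}$, where the implied constant is absolute.
\end{thm}

Both parts of \cite[Theorem 1]{BKK} follow, with $c=1/5$ and $\delta=1/2$. The threshold $35$ and the condition $n\ge(\log H)^3$ are no longer needed.

The method is not tied to intervals. From now on, $\mu$ is a probability measure on $\Z$, and $A$ is the polynomial \eqref{eq:A} of degree $n\ge2$ whose coefficients $a_0,\dots,a_{n-1}$ are independent with law $\mu$. We put $\|\mu\|_\infty=\max_a\mu(a)$. The next result excludes divisors of small degree, however large the support is.

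\begin{thm}\label{thm:small}
There is an absolute constant $c>0$ with the following property. Let $H\ge3$ and $\eps>0$, and suppose that $\mu$ is supported on $[-H,H]$ and that $\|\mu\|_\infty\le1-\eps$. If $\theta=c\eps/\log H$, then
\[
\P\big(A\text{ has a non-constant divisor of degree}\le\theta n\,\big|\,a_0\ne0\big)\ll\eps^{-2}n^{-1/4}.
\]
\end{thm}

This contains \cite[Theorem 2]{BKK}, which gives the bound $n^{-c}$ for $\theta=c'\eps/(\log H)^5$ and $n\ge C\eps^{-20000}(\log H)^{10^6}$. When $H$ is not too large, we obtain irreducibility.

\begin{thm}\label{thm:general}
Let $H\ge1$ and $\eps>0$, and suppose that $\mu$ is supported on $[-H,H]$ and that $\|\mu\|_\infty\le1-\eps$. Then
\[
\P\big(A\text{ is reducible}\,\big|\,a_0\ne0\big)\ll_\eps\|\mu\|_\infty H^{1/2}n^{-1/4}.
\]
\end{thm}

This contains \cite[Theorem 3]{BKK}. Indeed, it is assumed there that $H$ is large and that $\sum_a\mu(a)^2\le\min\{H^{-4/5},n^{1/16}/H\}/(\log H)^2$. Then $\|\mu\|_\infty\le1/2$ and $\|\mu\|_\infty H^{1/2}\le n^{1/32}/\log H$, so our bound is at most $n^{-7/32}$. For a fixed measure, Theorem~\ref{thm:general} reads as follows.

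\begin{cor}\label{cor:fixed}
If $\mu$ is finitely supported and is not a point mass, then $A$, conditioned on $a_0\neq0$, is irreducible with probability $1-O_\mu(n^{-1/4})$.
\end{cor}

To our knowledge, this was previously available only under the hypothesis of \cite{BV}. For coefficients $\pm1$, irreducibility with high probability was known unconditionally along special sequences of degrees \cite{BHKP}.

\begin{rem}
The paper \cite{BKK} has further results that we do not reprove. They concern Galois groups, coefficients that are not identically distributed, and sparse sets such as the odd powers. Theorem~\ref{thm:general} covers these sets only when their elements are not too large in terms of $n$.
\end{rem}

\subsection*{Notation}
Implied constants are absolute, except for dependence shown by a subscript. We write $\T=\R/\Z$, $e(x)=e^{2\pi ix}$ and $\hat\mu(x)=\sum_a\mu(a)e(ax)$. If $F$ is a power series with absolutely summable coefficients, then $\|F\|_2$ is the $\ell^2$ norm of these coefficients, so that $\|F\|_2^2=\int_\T|F(e(x))|^2\dee x$. We call $F$ a \emph{weight} if, in addition, $F(0)=1$.

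The \emph{Mahler measure} of a monic polynomial $D(T)=\prod_{i=1}^d(T-\alpha_i)$ is
\[
M(D)=\prod_{i=1}^d\max\{1,|\alpha_i|\}.
\]
It is multiplicative and at least $1$. Put $\beta_i=\overline{\alpha_i}$ if $|\alpha_i|\le1$, and $\beta_i=1/\alpha_i$ otherwise. Then $|\beta_i|\le1$ and, factor by factor,
\begin{equation}\label{eq:reflect}
|D(z)|=M(D)\,|W_D(z)|\quad\text{for }|z|=1,\qquad\text{where}\quad W_D(z)=\prod_{i=1}^d(1-\beta_iz).
\end{equation}
Since $W_D$ is a weight, we have $\|W_D\|_2\ge1$. This gives Landau's inequality $M(D)\le\|D\|_2$.

Finally, $\CD(d,X)$ is the set of monic $D\in\Z[T]$ of degree $d$ with $M(D)\le X$.

\section{Outline of the proofs}\label{sec:outline}

Take $\CN=\{1,\dots,N\}$ for the moment. If $A$ is reducible, then Gauss's lemma writes it as a product of two non-constant monic polynomials in $\Z[T]$. In \cite{BKK}, one studies the factor of smaller degree. We study the factor of smaller Mahler measure. Landau's inequality gives $M(A)\ll N\sqrt n$, so this factor has measure $\ll N^{1/2}n^{1/4}$. We will see that there are few enough such polynomials to exclude them one at a time, in all degrees up to $n$. A union bound over possible divisors is also how Konyagin \cite{Kon} treated factors of small degree.

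\subsection{Counting the possible divisors}
The following estimate is the new ingredient.

\begin{prop}\label{prop:count}
For each $\eta>0$ there is a constant $K=K(\eta)$ such that
\[
\#\CD(d,X)\le e^{\eta d}\Big(1+\frac{KX}{\sqrt d}\Big)^d\qquad\text{for all }d\in\N\text{ and }X\ge1.
\]
\end{prop}

For comparison, Dubickas and Konyagin \cite{DK} proved the bound $X^{(1+\eta)d}$ for $X\ge2$ and large $d$. Dubickas \cite{Dub} obtained a subexponential bound for the polynomials whose measure equals a given integer below $d^{1/2-\eta}$. The ratio $X/\sqrt d$ is the one suggested by the volume computations of Chern and Vaaler \cite{CV}.

\subsection{Ruling out a given divisor}
The second ingredient is an anti-concentration estimate of a familiar kind. For cyclotomic $D$, similar bounds appear in \cite[Lemma 45]{BV} and in \cite{Baz}.

\begin{prop}\label{prop:divide}
There is an absolute constant $C$ with the following property. Suppose that $\|\mu\|_\infty\le1-\eps$ with $\eps>0$. If $D\in\Z[T]$ is monic of degree $d\in[1,n]$ and $D(0)\ne0$, then
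\[
\P(D\mid A)\le\bigg(\|\mu\|_\infty\min\bigg\{1,\,C\sqrt{\frac{d}{\eps n}}\bigg\}\bigg)^d.
\]
\end{prop}

\subsection{A master theorem}
When the two propositions are multiplied together, the factors $\sqrt d$ cancel, and we obtain a statement in which the degree of the divisor plays no role.

\begin{thm}\label{thm:master}
Suppose that $\|\mu\|_\infty\le1-\eps$ with $\eps>0$, and let $X\ge1$. Conditionally on $a_0\neq0$, the probability that $A$ has a non-constant monic divisor $D\in\Z[T]$ with $M(D)\le X$ is
\[
\ll_\eps\|\mu\|_\infty X/\sqrt n.
\]
\end{thm}

\begin{proof}
For $\eta>0$ and $1\le d\le n$, Propositions~\ref{prop:count} and~\ref{prop:divide} give
\begin{equation}\label{eq:union}
\sum_{\substack{D\in\CD(d,X)\\ D(0)\ne0}}\P(D\mid A)\le t_d^{\,d},
\qquad
t_d:=e^\eta\Big(1+\frac{KX}{\sqrt d}\Big)\|\mu\|_\infty\min\bigg\{1,\,C\sqrt{\frac d{\eps n}}\bigg\}.
\end{equation}
Take $\eta=\eps/2$, so that $e^\eta\|\mu\|_\infty\le e^{-\eps/2}$, and put $y=\|\mu\|_\infty X/\sqrt n$. Then
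\[
t_d\le e^{-\eps/2}+O_\eps(y)\qquad\text{and}\qquad t_d\ll_\eps y\sqrt d.
\]
The theorem is trivial unless $y$ is small in terms of $\eps$, so we may assume that $t_d\le e^{-\eps/4}$ for all $d$. Hence
\[
\sum_{d=1}^nt_d^{\,d}\ll_\eps y\sum_{d\ge1}\sqrt d\,e^{-\eps(d-1)/4}\ll_\eps y.
\]
It remains to note that $\P(a_0\ne0)\ge\eps$, and that no divisor of $A$ vanishes at $0$ when $a_0\neq0$.
\end{proof}

\subsection{Summary}
We deduce Theorems~\ref{thm:main} and~\ref{thm:general} in \S\ref{sec:deduce}. Proposition~\ref{prop:count} is proved in \S\ref{sec:count}, and Proposition~\ref{prop:divide} in \S\ref{sec:divide}. The last section proves Theorem~\ref{thm:small} and is not needed for the other results. The proof of Theorem~\ref{thm:main} uses only textbook facts. For general $\mu$ we quote one classical result, Kesten's concentration inequality \eqref{eq:kesten}.

\section{Deduction of Theorems~\ref{thm:main} and~\ref{thm:general} from Theorem~\ref{thm:master}}\label{sec:deduce}

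\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mu$ be uniform on $\CN$. Conditioned on $a_0\ne0$, the polynomial $A$ is uniform in $\Upsilon_\CN(n)$. The result follows from Theorem~\ref{thm:master}, with $\eps=1/2$ and $\|\mu\|_\infty=1/N$, and the next lemma.

\begin{lem}
Let $n,N\ge2$, and let $\CN$ be a set of $N$ consecutive integers. Every reducible $A\in\Upsilon_\CN(n)$ has a non-constant monic divisor $D\in\Z[T]$ with $M(D)\le7N^{1/2}n^{1/4}$.
\end{lem}

\begin{proof}
Write $A=D_1D_2$ with $D_1,D_2\in\Z[T]$ monic and non-constant, and let $H=\max_{a\in\CN}|a|\ge1$. The coefficients of $(T-1)A$ are $1$, $a_{n-1}-1$, $-a_0$ and the $n-1$ differences $a_{j-1}-a_j$, which lie in $[-N,N]$. By Landau's inequality,
\[
M(D_1)M(D_2)=M\big((T-1)A\big)\le4H+N\sqrt n.
\]
If $H\le10N\sqrt n$, then the right side is at most $41N\sqrt n$, and we are done.

Suppose that $H>10N\sqrt n$, so that $H>20$ and $M(D_1)M(D_2)\le5H$. In this case, a single root accounts for $M(A)$ up to a constant factor. Indeed, $|a_{n-1}|\ge H-N\ge0.9H$. For real $x$ with $|x+a_{n-1}|\le2$, we therefore have $|x|\ge0.8H$ and
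\[
\bigg|\frac{A(x)}{x^{n-1}}-(x+a_{n-1})\bigg|\le\frac{H}{|x|-1}<2.
\]
So $A$ changes sign on this interval, and it has a root of modulus at least $0.8H$. The factor with this root has measure at least $0.8H$, and the other one has measure at most $5/0.8<7$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
We have $M(A)\le\|A\|_2\le2H\sqrt n$. If $A$ is reducible, it thus has a non-constant monic divisor in $\Z[T]$ of measure at most $X=(2H\sqrt n)^{1/2}$. Now apply Theorem~\ref{thm:master}.\qed

\part{The estimates}

\section{Polynomials of small Mahler measure}\label{sec:count}

In this section we prove Proposition~\ref{prop:count}. A polynomial of small measure can have huge coefficients, as $(T-1)^d$ shows. A theorem of Szeg\H o says that multiplication by a weight repairs this: $M(D)$ is the infimum of $\|WD\|_2$ over all weights $W$. We do not use that theorem, but it suggests the plan. We first show that each weight makes $\|WD\|_2$ small for only a few $D$. We then show that, if we accept the loss of a constant factor, a list of $e^{\eta d}$ weights serves all $D$ of degree $d$.

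We will use twice the fact that a continuous function $g\colon\R\to[0,\infty)$ that first increases and then decreases satisfies
\begin{equation}\label{eq:unimodal}
\sum_{m\in\Z}g(m)\le\max g+\int_\R g.
\end{equation}

\subsection{A single weight}
Multiplication by a weight acts on coefficients by a triangular matrix with ones on the diagonal. So the usual count of lattice points in a ball by Gaussian sums applies (compare \cite{MO,RS}).

\begin{lem}\label{lem:lattice}
Let $W$ be a weight, $d\in\N$ and $R,\eta>0$. The polynomials $F\in\Z[T]$ with $\|WF\|_2\le R$ lie in at most
\[
e^{\eta d}\Big(1+\frac{2R}{\sqrt{\eta d}}\Big)^d
\]
residue classes modulo $T^d$.
\end{lem}

\begin{proof}
Write $W=1+\sum_{j\ge1}w_jT^j$ and $F=\sum_{j\ge0}f_jT^j$. The coefficient of $T^j$ in $WF$ is
\[
c_j=f_j+(w_1f_{j-1}+\cdots+w_jf_0).
\]
By \eqref{eq:unimodal}, we have $\sum_{f\in\Z}e^{-t|f+y|^2}\le1+\sqrt{\pi/t}$ for all $t>0$ and all complex $y$. Summing over $f_{d-1}$, then over $f_{d-2}$, and so on, we get
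\[
\sum_{f_0,\dots,f_{d-1}\in\Z}e^{-t(|c_0|^2+\cdots+|c_{d-1}|^2)}\le\big(1+\sqrt{\pi/t}\,\big)^d.
\]
Each class that we are counting contributes at least $e^{-tR^2}$ to the left side. Take $t=\eta d/R^2$.
\end{proof}

\subsection{Piecewise linear majorants}
Our weights will have modulus $e^{-\phi}$ on the unit circle, with $\phi$ taken from the family below. The lemma is a simple one-sided version of the entropy bounds of Birman and Solomjak \cite{BS}. Majorants of $\log|1-z|$ were used to bound polynomials on the circle by Carneiro and Vaaler \cite{CaV}.

\begin{lem}\label{lem:majorant}
Let $J\in\N$ and $L\ge1$. There is a set $\Phi$ of at most $(80L)^{2J-2}$ continuous, piecewise linear functions $\T\to\R$ of mean zero with the following property. If $h\colon\T\to\R$ is smooth, $\int_\T h=0$ and $\int_\T|h''|\le LJ^2$, then $h\le\phi+5L$ for some $\phi\in\Phi$.
\end{lem}

\begin{proof}
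View $h$ as a periodic function on $\R$. For $j\in\Z$, put
\[
x_j=\frac jJ\qquad\text{and}\qquad b_j=\frac1J\int_{x_{j-1}}^{x_{j+1}}|h''|,\qquad\text{so that}\qquad\sum_{j=1}^Jb_j\le2LJ.
\]
Let $\ell$ be the piecewise linear function that interpolates $h$ at the points $x_j$. On $[x_{j-1},x_{j+1}]$, any two values of $h'$ differ by at most $Jb_j$. The mean value theorem therefore gives
\begin{equation}\label{eq:mvt}
|h(x_{j+1})-2h(x_j)+h(x_{j-1})|\le b_j,
\qquad
|h-\ell|\le\min\{b_j,b_{j+1}\}\ \text{ on }[x_j,x_{j+1}].
\end{equation}
Now let $u$ be the piecewise linear function that takes the integer value $u_j=\lceil h(x_j)+b_j\rceil$ at $x_j$. On $[x_j,x_{j+1}]$ we have $u\ge\ell+\min\{b_j,b_{j+1}\}\ge h$. Moreover,
\[
\int_\T u=\int_\T(u-\ell)+\int_\T(\ell-h)\le\frac1J\sum_{j=1}^J(b_j+1)+\frac1J\sum_{j=1}^Jb_j\le5L.
\]
Hence $\phi=u-\int_\T u$ has mean zero and satisfies $h\le\phi+5L$.

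Let $\Phi$ be the set of all $\phi$ that arise in this way. If $J=1$, then $\Phi=\{0\}$, so let $J\ge2$. The integers $v_j=u_{j+1}-2u_j+u_{j-1}$, for $1\le j\le J$, determine $\phi$, because a periodic sequence whose second differences vanish is constant. By \eqref{eq:mvt},
\[
\sum_{j=1}^J|v_j|\le\sum_{j=1}^Jb_j+4\sum_{j=1}^J(b_j+1)\le14LJ.
\]
Using \eqref{eq:unimodal}, we conclude that
\[
\#\Phi\le e^J\Big(\sum_{v\in\Z}e^{-|v|/(14L)}\Big)^J\le e^J(1+28L)^J\le(80L)^J\le(80L)^{2J-2}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:count}}
Choose $k=k(\eta)\in\N$ with $(3200k)^{2/k}\le e^{\eta/2}$. Let $\Phi$ be given by Lemma~\ref{lem:majorant} with $J=\lceil d/k\rceil$ and $L=40k$. Since $J-1\le d/k$, we have $\#\Phi\le e^{\eta d/2}$.

Each $\phi\in\Phi$ has a Fourier series $\sum_{m\ne0}\gamma_me(mx)$ with $\gamma_{-m}=\overline{\gamma_m}$ and $\gamma_m\ll_\phi m^{-2}$. Hence
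\[
V_\phi(z)=\exp\Big(-2\sum_{m\ge1}\gamma_mz^m\Big)
\]
is a weight, and $|V_\phi(e(x))|=e^{-\phi(x)}$.

Let $D\in\CD(d,X)$, let $\beta_1,\dots,\beta_d$ be as in \eqref{eq:reflect}, and put $\rho=J/(J+1)$. If $|w|\le1$, then $1-w$ has non-negative real part, so
\[
|1-w|\le|1+1/J-w|\le e^{1/J}|1-\rho w|.
\]
As $d/J\le k$, relation \eqref{eq:reflect} yields
\begin{equation}\label{eq:smooth}
|D(e(x))|\le Xe^{k+h(x)},\qquad\text{where}\quad h(x)=\sum_{i=1}^d\log|1-\rho\beta_ie(x)|.
\end{equation}
The function $h$ is smooth and has mean zero, by the power series of $\log(1-w)$. With $w=\rho\beta_ie(x)$, the second derivative of $\log(1-w)$ with respect to $x$ is $4\pi^2w/(1-w)^2$. By Parseval's identity,
\[
\int_\T|h''|\le4\pi^2\rho\sum_{i=1}^d\int_\T\frac{\dee x}{|1-\rho\beta_ie(x)|^2}
=\sum_{i=1}^d\frac{4\pi^2\rho}{1-|\rho\beta_i|^2}
\le\frac{4\pi^2\rho d}{1-\rho}=4\pi^2dJ\le LJ^2.
\]
So $h\le\phi+200k$ for some $\phi\in\Phi$, and then \eqref{eq:smooth} gives
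\[
\|V_\phi D\|_2\le e^{201k}X.
\]
A monic polynomial of degree $d$ is determined by its class modulo $T^d$. We apply Lemma~\ref{lem:lattice} to each $V_\phi$, with $R=e^{201k}X$ and with $\eta/2$ in place of $\eta$, and we sum over $\phi\in\Phi$. The proposition follows with $K=3e^{201k}/\sqrt\eta$.\qed

\section{Divisibility by a given polynomial}\label{sec:divide}

\subsection{Moments of the Fourier transform}
If $\|\mu\|_\infty\le1-\eps$, then
\begin{equation}\label{eq:moment}
\int_\T|\hat\mu|^{2k}\ll\frac{\|\mu\|_\infty}{\sqrt{\eps k}}\qquad\text{for all }k\in\N.
\end{equation}
Indeed, the integral equals $\sum_a\mu^{*k}(a)^2\le\|\mu^{*k}\|_\infty$, where $\mu^{*k}$ is the $k$-fold convolution of $\mu$. Kesten's inequality \cite{Kes}, for identically distributed summands with integer values, states that
\begin{equation}\label{eq:kesten}
\|\mu^{*k}\|_\infty\ll\frac{\|\mu\|_\infty}{\sqrt{k(1-\|\mu\|_\infty)}}.
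\end{equation}

In the setting of Theorem~\ref{thm:main}, we can check \eqref{eq:moment} directly. There, Euler's product for the sine gives
\[
|\hat\mu(x)|=\bigg|\frac{\sin\pi Nx}{N\sin\pi x}\bigg|=\prod_{j\ge1,\ N\nmid j}\bigg|1-\frac{N^2x^2}{j^2}\bigg|.
\]
The product shows that $|\hat\mu(x)|\le e^{-N^2x^2}$ for $|x|\le1/N$, and the quotient shows that $|\hat\mu(x)|\le1/2$ for $1/N\le|x|\le1/2$. Since $\int_\T|\hat\mu|^2=1/N$, we obtain
\[
\int_\T|\hat\mu|^{2k}\le\frac1N\sqrt{\frac\pi{2k}}+\frac{4^{1-k}}N\le\frac3{N\sqrt k}.
\]

\subsection{Proof of Proposition~\ref{prop:divide}}
Given $a_d,\dots,a_{n-1}$, only one choice of $a_0,\dots,a_{d-1}$ makes $A$ divisible by $D$. Hence $\P(D\mid A)\le\|\mu\|_\infty^d$. We take $C\ge2$, so this settles the case $d>n/2$. For $d\le n/2$, we prove the other bound by a H\"older argument that is standard for inequalities of Hal\'asz type \cite{Hal,FJZ}.

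Identify $\Z[T]/(D)$ with $\Z^d$, and let $v_j\in\Z^d$ be the class of $T^j$. Then $D\mid A$ if and only if $v_n+\sum_{j<n}a_jv_j=0$. By Fourier inversion,
\begin{equation}\label{eq:fourier}
\P(D\mid A)\le\int_{\T^d}\prod_{j=0}^{n-1}|\hat\mu(v_j\cdot\xi)|\dee\xi.
\end{equation}
Since $D(0)\ne0$, multiplication by $T$ is invertible on $\Q[T]/(D)$. Thus any $d$ consecutive vectors $v_j$ are linearly independent. For each $i\ge0$, the map $\xi\mapsto(v_j\cdot\xi)_{id\le j<(i+1)d}$ is therefore a surjective endomorphism of $\T^d$, and so it preserves Haar measure.

Let $k=\lfloor n/(2d)\rfloor\ge n/(4d)$. In \eqref{eq:fourier}, we keep the first $2k$ blocks of $d$ factors and bound the other factors by $1$. H\"older's inequality gives
\[
\P(D\mid A)\le\prod_{i=0}^{2k-1}\bigg(\int_{\T^d}\prod_{id\le j<(i+1)d}|\hat\mu(v_j\cdot\xi)|^{2k}\dee\xi\bigg)^{1/(2k)}=\bigg(\int_\T|\hat\mu|^{2k}\bigg)^d.
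\]
The proposition now follows from \eqref{eq:moment}.\qed

\medskip

The proofs of Theorems~\ref{thm:main}, \ref{thm:general} and~\ref{thm:master} are now complete.

\section{Divisors of small degree for measures of large support}\label{sec:small}

In Theorem~\ref{thm:small}, the height $H$ is arbitrary, so we must also exclude divisors of large measure. To remove the dependence on $H$, we compare the coefficients with lazy random signs, as is customary in Littlewood--Offord theory \cite[Chapter 7]{TV}.

\begin{lem}\label{lem:large}
Suppose that $\|\mu\|_\infty\le1-\eps$ with $\eps>0$. If $D\in\Z[T]$ is monic and $M(D)\ge200\eps^{-3/2}$, then $\P(D\mid A)\le e^{-\eps n/7}$.
\end{lem}

\begin{proof}
Let $r$ have the law of $a_0-a_1$ conditioned to be non-zero. Since $\P(a_0\ne a_1)\ge\eps$, we have
\[
|\hat\mu(x)|^2=1-\P(a_0\ne a_1)\,\E[1-\cos2\pi rx]\le\exp\big(-\eps\,\E[1-\cos2\pi rx]\big).
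\]
Let $d=\deg D$, let the vectors $v_j$ be as in \eqref{eq:fourier}, and put $s_j(\xi)=1-\cos(2\pi v_j\cdot\xi)$. The bound \eqref{eq:fourier} holds for every non-constant monic $D$. Together with Jensen's inequality, it gives
\[
\P(D\mid A)\le\E\int_{\T^d}\prod_{j=0}^{n-1}e^{-\eps s_j(r\xi)/2}\dee\xi
\le\int_{\T^d}\prod_{j=0}^{n-1}\Big(1-\frac{\eps s_j(\xi)}4\Big)\dee\xi.
\]
In the second step we used that $\xi\mapsto r\xi$ preserves Haar measure, and that $e^{-s}\le1-s/2$ for $0\le s\le1$.

The last integral equals $\P(D\mid G)$, where $G=\sum_{j<n}g_jT^j$ has independent coefficients with $\P(g_j=0)=1-\eps/4$ and $\P(g_j=1)=\P(g_j=-1)=\eps/8$. Each value of $G$ has probability at most $e^{-\eps n/4}$. If $G=DF$, then $F\in\Z[T]$ has degree less than $n$, and \eqref{eq:reflect} gives
\[
\|W_DF\|_2=\|G\|_2/M(D)\le\sqrt n/M(D).
\]
Take $\eta=\eps/20$, so that $2/(M(D)\sqrt\eta)\le\eta$. By Lemma~\ref{lem:lattice}, applied modulo $T^n$, there are at most $e^{2\eta n}=e^{\eps n/10}$ such $F$. The lemma follows, since $1/4-1/10>1/7$.
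\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Increasing $\eps$ strengthens the claim, so we may assume that $\eps=1-\|\mu\|_\infty$. We may also assume that $\theta n\ge1$ and that $\eps^8n$ exceeds a large absolute constant, as otherwise there is nothing to prove. Put
\[
X=(\eps n)^{1/4}\qquad\text{and}\qquad Y=6H\sqrt{\eps n}.
\]
Then $X$ is large, and $X\ge200\eps^{-3/2}$. Since $\P(a_0\ne0)\ge\eps$, it suffices to bound by $O(1/X)$ the unconditional probability that $A$ has a monic divisor $D\in\Z[T]$ with $D(0)\ne0$ and $1\le\deg D\le\theta n$. We distinguish three ranges of $M(D)$.

\medskip
\emph{Case 1: $M(D)\le X$.} We use \eqref{eq:union} with $\eta=1$, which gives $t_d\ll\sqrt{d/(\eps n)}+1/X$. Thus $t_d\ll\sqrt d/X$. If $c$ is small enough, we also have $t_d\le1/2$ for $d\le\theta n$. Hence $\sum_{d\le\theta n}t_d^{\,d}\ll1/X$.

\medskip
\emph{Case 2: $X<M(D)\le Y$.} Let $m=\lfloor\theta n\rfloor\ge\theta n/2$. The map $D\mapsto T^{m-\deg D}D$ sends these polynomials injectively into $\CD(m,Y)$. We have $Y/\sqrt m\ll H\sqrt{\eps/\theta}\le H^2/\sqrt c$. By Proposition~\ref{prop:count} with $\eta=1$,
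\[
\log\#\CD(m,Y)\ll\theta n\log(H/c)\ll c\log(1/c)\,\eps n.
\]
So $\#\CD(m,Y)\le e^{\eps n/14}$ if $c$ is small enough. By Lemma~\ref{lem:large}, this case has probability at most $e^{-\eps n/14}\ll1/X$.

\medskip
\emph{Case 3: $M(D)>Y$.} Here $M(A)>Y$ as well. Choose $b\in\Z$ with $\mu(b)=1-\eps$. If at most $2\eps n$ of the $a_j$ differ from $b$, then $(T-1)A$ has at most $4\eps n+3$ non-zero coefficients, each of modulus at most $2H$, and Landau's inequality gives $M(A)\le Y$. So more than $2\eps n$ of the $a_j$ differ from $b$. By Chebyshev's inequality, this has probability at most $1/(\eps n)\le1/X$.
\end{proof}

\end{document}
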